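\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathbf M}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ModL}{\mathrm{Mod}_p\mathrm L}

\begin{document}

\title[The finer classification of constraint problems]{The finer complexity classification of constraint problems over finite templates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The constraint satisfaction problem over a finite relational structure is known to be in P or NP-complete. We determine its complexity up to $\mathrm{AC}^0$ Turing reductions. Every such problem is NP-complete, P-complete, first order definable, or equivalent to a finite family of problems drawn from undirected reachability, directed reachability and linear equations over prime fields. The family is read off from the structures that the template pp-constructs. This extends the Boolean classification of Allender, Bauland, Immerman, Schnoor and Vollmer to all finite domains. The upper bounds conjectured by Larose and Tesson for logspace and nondeterministic logspace are special cases.
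\end{abstract}

\maketitle

\section*{Introduction}

\noindent A finite relational structure $\A$, the \emph{template}, determines the problem $\CSP(\A)$ of deciding whether a system of constraints built from its relations has a solution. Schaefer~\cite{Sch} proved that over two elements each of these problems is in P or NP-complete. Feder and Vardi~\cite{FV} conjectured the same for all finite templates, Bulatov, Jeavons and Krokhin~\cite{BJK} proposed an algebraic dividing line, and Bulatov~\cite{Bul} and Zhuk~\cite{Zhu} confirmed it.

The dichotomy leaves graph reachability, linear algebra and Horn satisfiability in a single class. For two-element templates, Allender, Bauland, Immerman, Schnoor and Vollmer~\cite{ABISV} went further: every problem is in $\mathrm{AC}^0$ or is complete for one of L, NL, $\oplus$L, P and NP. Larose and Tesson~\cite{LT} extended the lower bounds to all finite templates, with $\ModL$ in place of $\oplus$L, and conjectured matching upper bounds for L and NL. Bul\'in, Deli\'c, Jackson and Niven~\cite{BDJN} showed that every template can be replaced by a digraph without changing its logspace degree or the relevant algebraic properties. Thus the finer classification is no easier for digraphs than in general.

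Upper bounds below P have been found for special classes. Templates with a majority polymorphism~\cite{DK}, and more generally a near-unanimity polymorphism~\cite{BKW}, give problems in NL. Templates of bounded width with a Maltsev polymorphism give problems in L~\cite{DL}, and Kazda~\cite{Kaz} proved that congruence $n$-permutability turns linear Datalog into symmetric Datalog. A recent preprint of Deli\'c and Syed~\cite{DS} places Maltsev templates in DET. Whether every template that cannot express Horn satisfiability gives a problem in NC is listed as open in~\cite{Bod}.

In this paper we show that the known lower bounds, taken together, are always tight. The upper bound comes from a test that fixes a few variables and then checks paths and linear equations. Tests of this general kind appear in the work of Kozik~\cite{Koz} and \'O~Conghaile~\cite{OC}. Very recently Zhuk~\cite{Zhu26} proved that a singleton algorithm based on arc consistency and integer linear equations solves all tractable CSPs. We need two further features: the test must be nested only to a \emph{constant depth}, and it may compute modulo $p$ only when the template itself expresses linear equations modulo $p$. We prove that such a test is correct whenever Horn satisfiability cannot be expressed.

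The proof uses absorption~\cite{BK} and tame congruence theory~\cite{HM}. It does not depend on~\cite{Bul,Zhu,Zhu26}. The idea of shrinking domains by polynomial retractions comes from Mar\'oti~\cite{Mar} and Bulatov~\cite{Bul}. Here the retractions occur only in the analysis, and the algorithm never has to find them.

\subsection*{Organization of the paper}
Section~\ref{sec:main} states the results and Section~\ref{sec:back} collects the tools. Section~\ref{sec:test} describes the test. Section~\ref{sec:ind} derives the classification from the correctness of the test and sets up an induction on the domains. The induction step occupies Sections~\ref{sec:aff}--\ref{sec:end}. Section~\ref{sec:disc} contains remarks and open problems.

\section{The main results}\label{sec:main}

\noindent Let $\A$ be a finite relational structure with finitely many relations.

\medskip
\noindent\fbox{\parbox{0.8\textwidth}{$\mathbf{CSP}(\A)$\\
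INSTANCE: A finite conjunction of atomic formulas in the signature of $\A$.\\
QUESTION: Is the conjunction satisfiable in $\A$?}}
\medskip

\noindent We compare $\A$ with the following templates, where $p$ is a prime.

\medskip
\begin{center}
\begin{tabular}{lll}
template & problem & complete for\\ \hline
$\mathbb K_3=(\{0,1,2\};\neq)$ & $3$-colorability & NP\\
$\mathbb H=(\{0,1\};x\wedge y\to z,\{0\},\{1\})$ & Horn satisfiability & P\\
$\mathbb L_p=(\Z_p;x+y=z,\{1\})$ & linear equations & $\ModL$\\
$\mathbb O=(\{0,1\};\leq,\{0\},\{1\})$ & directed unreachability & NL\\
$\mathbb E=(\{0,1\};=,\{0\},\{1\})$ & undirected unreachability & L
\end{tabular}
\end{center}
\medskip

The \emph{profile} of $\A$ is the family consisting of $\CSP(\mathbb E)$ and those of the problems $\CSP(\mathbb O)$, $\CSP(\mathbb L_2)$, $\CSP(\mathbb L_3),\dots$ whose templates $\A$ pp-constructs. A problem \emph{reduces} to a finite family if it is decided by uniform circuits of constant depth and polynomial size with oracle gates for the members of the family. It is \emph{equivalent} to the family if, in addition, each member reduces to it.

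\begin{thm}\label{thm:main}
Let $\A$ be a finite relational structure.
\begin{enumerate}[label=(\roman*)]
\item If $\A$ pp-constructs $\mathbb K_3$, then $\CSP(\A)$ is NP-complete.
\item If $\A$ pp-constructs $\mathbb H$ but not $\mathbb K_3$, then $\CSP(\A)$ is P-complete.
\item If $\A$ does not pp-construct $\mathbb H$, then its profile is finite, and $\CSP(\A)$ is either first order definable or equivalent to the profile.
\end{enumerate}
\end{thm}

\begin{proof}
Items (i) and (ii) follow from~\cite{BJK,LT,BOP} and the dichotomy theorem~\cite{Bul,Zhu}. Item (iii) is new and is proved in Section~\ref{sec:ind}.
\end{proof}

The classes L, NL, $\ModL$ and $\mathrm{NC}^2$ are closed under our reductions (see~\cite{BDHM,HRV} for $\ModL$). This gives the following special cases.

\begin{cor}\label{cor:main}
Suppose that $\A$ does not pp-construct $\mathbb H$. Then $\CSP(\A)$ is in $\mathrm{NC}^2$. Moreover:
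\begin{enumerate}[label=(\roman*)]
\item if $\A$ pp-constructs no $\mathbb L_p$, then $\CSP(\A)$ is in NL;
\item if $\A$ pp-constructs neither $\mathbb O$ nor any $\mathbb L_p$, then $\CSP(\A)$ is in L;
\item if $\A$ pp-constructs $\mathbb L_p$ but neither $\mathbb O$ nor any other $\mathbb L_q$, then $\CSP(\A)$ is $\ModL$-complete.
\end{enumerate}
\end{cor}

\noindent Item (i) applies to every core whose polymorphisms generate a congruence join-semidistributive variety, and (ii) applies if the variety is also congruence $n$-permutable. These are the upper bounds in the conjectures of Larose and Tesson, called the \emph{Finer CSP complexity conjectures} in~\cite{BDJN}.

\section{Background and definitions}\label{sec:back}

\subsection{Primitive positive constructions}
A structure $\A$ \emph{pp-constructs} $\mathbb B$ if $\mathbb B$ is homomorphically equivalent to a structure on a power of $A$ whose relations are primitive positive definable in $\A$. Then $\CSP(\mathbb B)$ is logspace reducible to $\CSP(\A)$. An identity has \emph{height one} if each side contains exactly one operation symbol. By~\cite{BOP}, $\A$ pp-constructs $\mathbb B$ if and only if every finite set of height one identities satisfiable by polymorphisms of $\A$ is satisfiable by polymorphisms of $\mathbb B$. Also, $\A$ and its core expanded by all singletons pp-construct each other.

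The polymorphisms of $\mathbb H$ are the conjunctions of variables. Those of $\mathbb L_p$ are the maps $\sum a_ix_i$ with $\sum a_i=1$.

\subsection{Algebra}
Our algebras are finite and, apart from the induced algebras of the next subsection, idempotent. An algebra is \emph{Taylor} if its term operations satisfy a set of height one identities that projections do not. A nonempty subuniverse $B$ \emph{absorbs} $\mathbf C$ \emph{by} a term $g$ if $g$ takes values in $B$ whenever all arguments but one lie in $B$. Absorption is transitive, it is inherited by surjective images, preimages and nonempty intersections with subalgebras, and two absorptions have a common witness. An algebra is \emph{absorption-free} if no proper subuniverse absorbs it. A product of absorption-free algebras is absorption-free. We write $\Delta$ for the equality relation. A subdirect binary relation is \emph{linked} if it is connected as a bipartite graph.

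We use the following results about Taylor algebras.
\begin{enumerate}[label=(A\arabic*)]
\item There are cyclic terms of every prime arity greater than the size of the algebra~\cite{BK}.
\item A compatible digraph without sources and sinks that has a closed oriented walk of algebraic length one has a loop~\cite{BKN}.
\item If $R\leq\mathbf B\times\mathbf C$ is subdirect and linked, $\mathbf C$ is absorption-free and $B'$ is a minimal absorbing subuniverse of $\mathbf B$, then $B'\times C\subseteq R$~\cite[Section~2]{BK}.
\item An abelian Taylor algebra is an affine module~\cite{HM}. In particular it is absorption-free.
\item Every Taylor algebra has a \emph{minimal Taylor} reduct, that is, a Taylor reduct with no proper Taylor reduct. Subalgebras, finite powers and quotients of minimal Taylor algebras are minimal Taylor. If $\{b\}$ absorbs a minimal Taylor algebra $\mathbf T$, then $(\{b\}\times T)\cup(T\times\{b\})$ is a subuniverse of $\mathbf T^2$~\cite[Section~5, in particular Theorem~5.9]{BBBKZ}.
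\end{enumerate}

The first lemma is a known consequence of (A2); compare~\cite{BKW}.

\begin{lem}\label{lem:loop}
Let $\mathbf W$ be Taylor and let $Q\leq\mathbf W^2$ be subdirect. Suppose that a term $g$ takes values in $Q$ whenever one argument lies in $\Delta$ and the others lie in $Q$. Then $Q$ meets $\Delta$.
\end{lem}

\begin{proof}
Let $g$ be $m$-ary and take a directed walk $a_0,\dots,a_{m-1}$ in $Q$. Start all arguments of $g$ at $a_0$. In step $i$, for $i=1,\dots,m$, let the $i$th argument wait while the others advance. This gives a directed walk of length $m$ from $a_0$ to $a_{m-1}$, so (A2) applies.
\end{proof}

\begin{lem}\label{lem:collapse}
Let $\mathbf W$ be Taylor, let $g$ be a term, and let $W_0$ be minimal among the subuniverses that absorb $\mathbf W$ by $g$. Let $\mathcal P$ be a monoid of maps $W\to W$ preserving $W_0$. Suppose that $\mathcal P$ is closed under pointwise application of terms, and of $g$ with one argument replaced by any constant from $W$. Then some member of $\mathcal P$ is constant on $W_0$.
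\end{lem}

\begin{proof}
For $a,b\in W_0$ consider $Q=\{(\pi(a),\pi(b))\mid\pi\in\mathcal P\}\leq\mathbf W_0^2$. Both projections of $Q$ absorb $\mathbf W$ by $g$, so they equal $W_0$. By Lemma~\ref{lem:loop} some $\pi\in\mathcal P$ identifies $a$ and $b$. Now compose such maps.
\end{proof}

\subsection{Minimal sets}
Let $\alpha\prec\beta$ be congruences of a finite algebra. An \emph{$(\alpha,\beta)$-minimal set} $U$ is a minimal range of a unary polynomial $f$ with $f(\beta)\not\subseteq\alpha$. We need these facts from~\cite{HM}.
\begin{enumerate}[label=(M\arabic*)]
\item $U$ is the range of a polynomial $e$ with $e^2=e$, and all minimal sets are polynomially isomorphic. Each pair in $\beta\setminus\alpha$ is sent outside $\alpha$ by some polynomial with range in $U$. Each $f$ as above maps some minimal set onto a minimal set. In the algebra induced on $U$, the restriction of $\beta$ covers that of $\alpha$ (Lemma~2.4 and Theorem~2.8).
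\item If $\beta=1$ and the type is $\mathbf 2$, then the algebra induced on $U$ is Maltsev, nilpotent and of prime power order, and the identity is its only nonconstant polynomial $e$ with $e^2=e$ (Theorems~4.31 and~13.9).
\item If $\beta=1$ and the type is $\mathbf 3$ or $\mathbf 4$, then $|U|=2$ (Lemma~4.17).
\end{enumerate}
We also use the description of central extensions in~\cite[Chapter~7]{FM}.
\begin{enumerate}[label=(M\arabic*),resume]
\item If $m$ is a Maltsev operation on $U$ and $\gamma$ is a central congruence of $(U;m)$, then $U$ can be identified with $U/\gamma\times N$, for an abelian group $N$, so that the second coordinate of $m$ is $x-y+z$ plus a function of the first coordinates.
\end{enumerate}

\subsection{Instances}
Fix $r\geq2$. An \emph{instance} $I$ has a finite set $V$ of variables, finite domains $D_v$, and constraints $(S,R)$, where $S\subseteq V$, $|S|\leq r$ and $R\subseteq D_S=\prod_{v\in S}D_v$. We write $I[v\in B]$ and $I[S=a]$ for the instances obtained by shrinking the indicated domains and restricting all relations accordingly. A value or tuple is \emph{true} if it extends to a solution. The \emph{projection} of $I$ to $V'\subseteq V$ is obtained by projecting every constraint. To \emph{split} a variable is to replace it by several copies and distribute its constraints among them.

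A \emph{polymorphism} of $I$ is a family $f=(f_v)$ of operations on the domains that preserves all constraints. Polymorphisms are closed under composition and under substitution of a solution for an argument. If $e$ is a unary polymorphism with $e^2=e$, then the \emph{retract} $e(I)$ is obtained by shrinking each $D_v$ to $e_v(D_v)$. For a unary polymorphism $\pi$, we write $\pi^\omega$ for the power $e$ of $\pi$ with $e^2=e$. An \emph{absorbing element} of a binary operation $\vee$ is an element $z$ with $z\vee x=x\vee z=z$ for all $x$.

A \emph{pseudo-solution modulo $p$ of level $\ell$} is a family of functions $\mu_S:D_S\to\Z_p$, for $|S|\leq\ell$, with the following properties: each has total sum $1$; for $T\subseteq S$, the marginal of $\mu_S$ on $D_T$ is $\mu_T$; and the tuples in the support of $\mu_S$ satisfy all constraints with scope inside $S$.

\section{A test of constant depth}\label{sec:test}

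\noindent Fix a finite set $P$ of primes.

\begin{defi}
An instance is \emph{$0$-viable} if all its domains and relations are nonempty. A tuple $a\in D_S$ is \emph{$k$-viable} in $I$ if $I[S=a]$ is $k$-viable, and $\Omega_k(I,S)$ is the set of these tuples. An instance $I$ is \emph{$(k+1)$-viable} if it is $k$-viable and the following hold.
\begin{enumerate}
\item[(P)] For every sequence $v_0,\dots,v_m$ of variables there are values $a_0,\dots,a_m$ such that, for each $i\geq1$, some tuple in $\Omega_k(I,\{v_{i-1},v_i\})$ takes the values $a_{i-1},a_i$ at $v_{i-1},v_i$.
\item[(L)] For every $p\in P$ there is a pseudo-solution modulo $p$ of level $k+1$ in which each $\mu_S$ is supported on $\Omega_k(I,S)$.
\end{enumerate}
A variable is \emph{$k$-full} if all its values are $k$-viable. The instance is \emph{$k$-exact} if every $k$-viable value of every variable is true.
\end{defi}

By (P), a $(k+1)$-viable tuple extends to a $k$-viable tuple on any one further variable. The \emph{pruned} instance $I^{(k)}$ is obtained by shrinking each $D_v$ to $\Omega_k(I,v)$ and adding all the binary constraints $\Omega_k(I,\{u,v\})$. In the next lemma, statements about tuples include the empty tuple, and hence apply to instances.

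\begin{lem}\label{lem:test}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Solvable instances are $k$-viable for all $k$.
\item Let $I_1,\dots,I_m,J$ have the same variables and scopes. Suppose that maps $f_v$ send the products of the domains of the $I_i$ into the domains of $J$, and the products of corresponding relations into the relations of $J$. If all $I_i$ are $k$-viable, then so is $J$.
\item A $k$-viable tuple remains $k$-viable when constraints are deleted, the instance is projected, or variables are split and the copies are given equal values.
\item $I^{(k)}$ has the same solutions as $I$ and inherits its polymorphisms. Every $(k+r+j)$-viable tuple of $I$ is $j$-viable in $I^{(k)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Items (i)--(iii) follow by induction on $k$. For (i), use the values of a solution in (P) and point masses in (L). For (ii), the induction hypothesis shows that $f$ maps $\prod_i\Omega_k(I_i,S)$ into $\Omega_k(J,S)$. So we may apply $f$ to the values given by (P), and push forward the product of the pseudo-solutions. In particular, enlarging domains and relations preserves viability. For (iii), let $h$ be the natural map from the variables of the new instance $J$ to those of $I$. By induction and the last remark, $a\mapsto a\circ h$ maps $\Omega_k(I,h(S))$ into $\Omega_k(J,S)$. Both (P) and (L) transfer along this map.

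The first part of (iv) follows from (i) and (ii). For the second part, we show that if a restriction $I'$ of $I$ is $(k+r+j)$-viable, then the same restriction of $I^{(k)}$ is $j$-viable. For $j=0$, fix the variables of any scope one at a time to obtain a $k$-viable tuple on it. For the step from $j$ to $j+1$, the witnesses for (P) and (L) in $I'$ are witnesses in the pruned instance, by the induction hypothesis.
\end{proof}

We will use Lemma~\ref{lem:test} constantly, often without mention. For example, by (ii) a retraction $e$ maps $k$-viable tuples of $I$ to $k$-viable tuples of $e(I)$.

\begin{prop}\label{prop:eval}
Let $\A$ contain all singletons and not pp-construct $\mathbb H$, and suppose that $\A$ pp-constructs $\mathbb L_p$ for all $p\in P$. For every $k$, some set of instances of $\CSP(\A)$ contains all solvable instances, contains only $k$-viable instances, and reduces to a finite part of the profile of $\A$.
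\end{prop}

\begin{proof}
The sets $\Omega_k(I,S)$ needed to decide $(k+1)$-viability are found by polynomially many parallel tests of $k$-viability. Condition (L) is then one linear system for each $p\in P$. For (P), form the digraph on pairs $(v,B)$ with $B\subseteq D_v$, in which $(u,B)$ points to $(v,B')$ when $B'$ is the image of $B$ under $\Omega_k(I,\{u,v\})$. Condition (P) fails exactly when some $(v,\varnothing)$ is reachable from some $(u,D_u)$. Since $k$ is fixed, this proves the claim if $\A$ pp-constructs $\mathbb O$.

Otherwise the polymorphisms of $\A$ generate a variety omitting types $\mathbf 1$, $\mathbf 4$ and $\mathbf 5$ (see~\cite{LT}), which is congruence $n$-permutable for some $n$~\cite[Theorem~9.14]{HM}. Kazda~\cite{Kaz} proved that every such template has a symmetric Datalog program that rejects no solvable instance and rejects every unsolvable path instance. Apply this to the template of all unary and binary invariant relations of $\A$. The program runs in logspace~\cite{ELT,Rei}.

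Now modify the recursion. In place of checking (P), run this program on the binary instance whose relations are generated, under the polymorphisms of $\A$, by the pairs accepted at the previous depth. Solvable instances are still accepted. By induction the generated relations lie inside the invariant relations $\Omega_k(I,\{u,v\})$. If (P) fails, an unsolvable path therefore maps homomorphically to the binary instance, and the program rejects. Hence accepted instances are viable.
\end{proof}

\section{The classification}\label{sec:ind}

\subsection{The result}
Fix $n$ and a finite set $\Sigma$ of height one identities that is not satisfiable by polymorphisms of $\mathbb H$, nor by those of any $\mathbb L_q$ with $q\leq n$ and $q\notin P$. Let $\V$ be the variety of idempotent algebras satisfying $\Sigma$. Its finite members are Taylor and omit types $\mathbf 1$ and $\mathbf 5$~\cite[Theorem~9.8]{HM}. A \emph{$\V$-instance} is an instance whose domains are members of $\V$ with at most $n$ elements and whose relations are subuniverses.

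\begin{thm}\label{thm:test}
There is $k$ such that every $k$-viable $\V$-instance is solvable.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} (iii)]
If $\CSP(\A)$ is not first order definable, then it is L-hard under first order reductions~\cite{LT}. Any logspace reduction to $\CSP(\A)$ can then be computed with oracle gates for $\CSP(\A)$. So every member of the profile reduces to $\CSP(\A)$.

For the converse, replace $\A$ by its core with all singletons. Let $n=|A|$ and let $P$ be the set of primes $p$ such that $\A$ pp-constructs $\mathbb L_p$. Since $\mathbb L_p$ has no cyclic polymorphism of arity $p$, (A1) gives $p\leq n$ for all $p\in P$. The polymorphisms of $\A$ satisfy a set $\Sigma$ as above, so instances of $\CSP(\A)$ are $\V$-instances. Apply Theorem~\ref{thm:test} and Proposition~\ref{prop:eval}.
\end{proof}

\subsection{The induction}
The class of $\V$-instances is closed under fixing values, pruning, projecting, splitting and factoring domains by congruences. It is also closed under retracts: we give $e(D_v)$ the basic operations $e\circ f$, which are idempotent and satisfy $\Sigma$. A domain that does not shrink keeps its operations. From now on instances are $\V$-instances unless we say otherwise.

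List the members of $\V$ with at most $n$ elements, up to isomorphism, in order of nondecreasing size. We prove Theorem~\ref{thm:test} for longer and longer initial segments of this finite list. It is trivial for one-element domains. Let $\M$ be the last algebra of the current segment. A variable is \emph{large} if its domain is isomorphic to $\M$, in which case we identify the domain with $\M$. An instance is \emph{small} if it has no large variables. The induction hypothesis gives $K_0$ such that
\[
\text{every $K_0$-viable tuple of a small instance is true.}
\]
Note that the large variables of $I^{(k)}$ are the $k$-full large variables of $I$. All constants below are independent of the instance.

Fix a minimal Taylor reduct of the product of the algebras on the list. For any algebra $\mathbf B$ obtained from these by finite products, subalgebras and quotients, let $\mathbf B^\circ$ be the corresponding reduct. It is minimal Taylor by (A5).

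\subsection{Outline of the induction step}
If $\M$ has a nontrivial abelian quotient, we argue directly (Section~\ref{sec:aff}). Otherwise we split the large variables that are sufficiently full, solve the resulting instance by induction, and merge the copies again two at a time (Section~\ref{sec:end}). In this way we only analyze solvable instances, whose solutions supply retractions. The retractions lead to instances with a unique true value at each large variable (Section~\ref{sec:unique}), and it is there that we show that long chains of deductions can be shortened. Section~\ref{sec:simple} provides the tools for an absorption-free $\M^\circ$.

\section{Abelian quotients}\label{sec:aff}

\noindent We begin with a statement about arbitrary instances. It rests on the bounded degree of polynomials in nilpotent algebras of prime power order; compare~\cite{BB,Aic}.

\begin{lem}\label{lem:nil}
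For every prime $p$ and every $d$ there is $\ell$ with the following property. Let $I$ be a binary instance with a Maltsev polymorphism $m$ such that each $(D_v;m_v)$ is nilpotent of order dividing $p^d$. If $I$ has a pseudo-solution modulo $p$ of level $\ell$, then $I$ is solvable.
\end{lem}

\begin{proof}
Refine a central series and apply (M4). Each domain then has at most $d$ coordinates in $\Z_p$, and the $j$th coordinate of $m(x,y,z)$ is $x_j-y_j+z_j$ plus a function of earlier coordinates. Functions on $D_V$ are polynomials in the coordinates. The pseudo-solution defines a linear functional $\mathsf E$ on polynomials of degree at most $\ell$, with $\mathsf E(1)=1$. If $\lambda$ is a function on the scope of a constraint that vanishes on its relation, then $\mathsf E(\lambda g)=0$ whenever $\deg g\leq\ell-2pd$.

Let $W_j$ be the set of assignments whose first $j$ coordinates satisfy the correspondingly truncated constraints. We prove by induction on $j$ that, for every $D$, if $\ell$ is large enough in terms of $p,d,D$, then $\mathsf E$ annihilates all polynomials of degree at most $D$ that vanish on $W_j$. For $j=d$ this gives $W_d\neq\varnothing$. For $j=0$ it is trivial.

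Assume the claim for $j$, so that $W_j\neq\varnothing$. Let $R$ be a constraint relation, with truncations $R_j$ and $R_{j+1}$. If $x,y\in R_{j+1}$ have the same truncation, then $m(x,y,z)$ is obtained from $z$ by adding $x-y$ to the coordinates number $j+1$. So the fibers of $R_{j+1}$ over $R_j$ are cosets of one subspace. For a tuple with truncation in $R_j$, let $\lambda_R$ be its difference from the corresponding fiber, modulo this subspace. Put $\lambda_R=0$ on all other tuples. Together these functions give a homomorphism $\lambda$ from $(W_j;m)$ to a vector space with the operation $x-y+z$, and $W_{j+1}=\lambda^{-1}(0)$. If $W_{j+1}=\varnothing$, then some linear form in $\lambda$ equals $1$ on $W_j$. By the claim for $j$ this is impossible for large $\ell$.

So take $o\in W_{j+1}$. Choose a basis $\lambda(w_1),\dots,\lambda(w_s)$ of $\lambda(W_j)$, and linear forms $u_i(x)$ in $\lambda(x)$ with $\lambda(x)=\sum u_i(x)\lambda(w_i)$ on $W_j$. Put $\tau_i(x)=m(x,w_i,o)$ and
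\[
\rho(x,u)=\tau_s^{u_s}\circ\dots\circ\tau_1^{u_1}(x),\qquad u\in\{0,\dots,p-1\}^s .
\]
Then $\rho(x,0)=x$, and $\rho(x,u(x))\in W_{j+1}$ for $x\in W_j$. Each factor $\tau_i^{u_i}$ adds to a coordinate a function of $u_i$ and the earlier coordinates of the same variable. By induction on $t$, the $t$th coordinates of $\rho$ have degree at most $(pd)^t$ in $(x,u)$, whatever $s$ is.

Let $f$ have degree at most $D$ and vanish on $W_{j+1}$. Then $F(x)=f(\rho(x,u(x)))$ has bounded degree and vanishes on $W_j$. Also $F-f=\sum u_i(x)g_i(x)$ with $g_i$ of bounded degree. Hence $\mathsf E(f)=\mathsf E(F)=0$ for large $\ell$.
\end{proof}

\begin{prop}\label{prop:aff}
The induction step holds if $\M$ has a nontrivial abelian quotient.
\end{prop}

\begin{proof}
Let $\M/\theta$ be simple and abelian, and let $d$ be a term acting on it as $x-y+z$. A unary polynomial of $\M$ acts on $\M/\theta$ as $x\mapsto ax+c$, and we call $a$ its \emph{slope}. The slopes form a simple ring of some characteristic $p\leq n$. Take an additive map from this ring to $\Z_p$ that preserves $1$. Applying it to the coefficients of the basic operations gives polymorphisms of $\mathbb L_p$ satisfying $\Sigma$. So $p\in P$.

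Let $\mu$ be a minimal congruence of $\M$. A polynomial \emph{collapses} $\mu$ if it is constant on each $\mu$-class. The slopes of these polynomials form an ideal, which leaves two cases.

\medskip
\noindent\textbf{Case 1.} \emph{A polynomial of slope $1$ collapses $\mu$.}

Write it as $g(x,\mathbf a)$, where $\mathbf a$ lists all elements of $M$. The term
$f(x,\mathbf y)=d(g(x,\mathbf y),g(y_1,\mathbf y),y_1)$
equals $x$ modulo $\theta$, and $f(x,\mathbf a)$ collapses $\mu$.

Let $I$ be $(2K_0+r)$-viable and let $X=\{x_1,\dots,x_t\}$ be its set of $K_0$-full large variables. Factoring the domains of $I^{(K_0)}$ at $X$ by $\mu$ gives a small $K_0$-viable instance. So there is an assignment $w$ such that each relation of $I$ contains a tuple equal to $w$ outside $X$ and $\mu$-related to $w$ on $X$. We may assume $t\geq1$. Define
\[
F_v(\mathbf y_1,\dots,\mathbf y_t)=f(\cdots f(f(w_v,\mathbf y_1),\mathbf y_2)\cdots,\mathbf y_t),
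\]
where $\mathbf y_i$ ranges over the product of the domains of $v$ in the instances $I[x_i=a]$, $a\in M$. For $v=x_i$ we have $\mathbf y_i=\mathbf a$, so $F_v$ is unchanged if $w_v$ is replaced by a $\mu$-related element. Therefore $F$ maps products of relations into the relations of $I$. By Lemma~\ref{lem:test}~(ii), $I$ stays $K_0$-viable when each large variable $v$ is confined to the $\theta$-class of $w_v$. This instance is small, hence solvable.

\medskip
\noindent\textbf{Case 2.} \emph{Every polynomial that collapses $\mu$ has slope $0$.}

Let $U$ be a $(\theta,1)$-minimal set, with Maltsev polynomial $m$, and fix $o\in U$. A polynomial with range $U$ does not collapse $\mu$, so $U$ contains a $(0,\mu)$-minimal set. By (M1) and (M2) this set is $U$. By (M1), any polynomial that does not collapse $\mu$ is a factor of a composition that permutes $U$, and so has nonzero slope. Thus polynomials of slope $0$ collapse $\mu$.

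The restriction $\mu|_U$ is a minimal congruence of a nilpotent algebra, so it is central. Apply (M4), and let $\delta:\mu|_U\to N$ be the difference of the second coordinates. Here $N$ is a $p$-group. Let $H$ be the set of unary polynomials of $\M$ with range in $U$. For $(a,b)\in\mu$ put $\zeta_h(a,b)=\delta(h(a),h(b))$ and $\zeta=(\zeta_h)_{h\in H}$. By (M1), $\zeta(a,b)=0$ if and only if $a=b$. If $h$ and $h'$ have the same slope, then $m(h(x),h'(x),o)$ has slope $0$ and collapses $\mu$, so $\zeta_h=\zeta_{h'}$. Changing the arguments of a term $f$ one at a time, we get
\[
\zeta_h(f(\mathbf a),f(\mathbf b))=\sum_i\zeta_{h\circ f_i}(a_i,b_i),\qquad f_i(x)=f(o,\dots,o,x,o,\dots,o).
\]
So $\zeta$ is a homomorphism from the algebra $\mu\leq\M^2$ onto a nontrivial abelian algebra $\mathbf G$, whose universe is a subgroup of $N^H$. By (A4) and minimality, the term operations of $\mathbf G^\circ$ are integer affine combinations.

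Let $I$ be $k$-viable for a large $k$. We may assume that every variable lies in the scope of one of the constraints $c=(S_c,R_c)$. Let $\mathbf W\leq\prod_c\mathbf R_c$ consist of the families that agree exactly at variables that are not large, and modulo $\mu$ at large variables. Let $R'_c$ be the projection of $W$ to $R_c$. Factoring all large domains by $\mu$ gives a small instance, so $R'_c\supseteq\Omega_{K_0}(I,S_c)$. Form the binary instance $I'$ whose variables are the constraints $c$, whose domains are the $R'_c$, and whose constraints demand exact agreement on shared variables. It suffices to solve $I'$. By (L), it has a pseudo-solution modulo $p$ of level $\lfloor k/r\rfloor$.

Pull back a maximal congruence of $\mathbf G^\circ$ to a congruence $\alpha$ of $\mathbf W^\circ\times\mathbf G^\circ$. Let the polynomial $e=e^2$ have an $(\alpha,1)$-minimal set as its range, and let $m'$ be a Maltsev polynomial of this set. The coefficient of $e$ on $G$ is prime to $p$, so $e$ is the identity on $G$. The minimal set is therefore $U'\times G$ for some $U'\subseteq W$, its order is a power of $p$, and $m'$ acts on $G$ as $x-y+z$.

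Both $e$ and $m'$ act on each $R'_c$, and they are polymorphisms of $I'$. Indeed, their parameters agree at a shared variable that is not large. At a shared large variable, measure the disagreement by $\zeta$. Then $e$ acts on disagreements as $x$ plus a constant, and $m'$ as $x-y+z$ plus a constant. Both constants vanish because $e(u)=m'(u,u,u)=u$ for $u\in U'$.

The domains of $e(I')$, with the operation $m'$, are quotients of $(U'\times G;m')$. So they are nilpotent, and their orders are powers of $p$ not exceeding $n^r$. Push the pseudo-solution forward by $e$ and apply Lemma~\ref{lem:nil}.
\end{proof}

\emph{For the rest of the proof we assume that $\M$ has no nontrivial abelian quotient.}

\section{Domains without absorption}\label{sec:simple}

\noindent In this section $\M^\circ$ is absorption-free. Fix a simple quotient $\mathbf S=\M/\theta$. It has type $\mathbf 3$ or $\mathbf 4$, and $\mathbf S^\circ$ is absorption-free.

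\begin{lem}\label{lem:rel}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A homomorphism from a finite subdirect product in $\V$ onto $\mathbf S$ factors through one coordinate.
\item Let $\Gamma\leq\Gamma_0\times\mathbf S^m$ be subdirect, let $b$ lie in a minimal absorbing subuniverse $B$ of $\Gamma_0^\circ$, and let $s\in S^m$. Suppose that, whenever one of the last $m$ coordinates is on $\Gamma$ a function of another of the $m+1$ coordinates, the tuple $(b,s)$ obeys this function. Then $(b,s)\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\alpha$ be the kernel. By (M3) there is a two-element $(\alpha,1)$-minimal set. By (M1), every congruence not contained in $\alpha$ identifies its two elements. Some projection kernel does not identify them.

(ii) Let $\Gamma_i$ be the projection to the coordinates $0,\dots,i$. The set $B_i=\Gamma_i\cap(B\times S^i)$ absorbs $\Gamma_i^\circ$. We show by induction that it is absorption-free and contains $(b,s_1,\dots,s_i)$. If coordinate $i+1$ is a function of the earlier ones, then $B_{i+1}\cong B_i$ and we use (i). Otherwise $\Gamma_{i+1}\leq\Gamma_i\times\mathbf S$ is linked, as $\mathbf S$ is simple, and $B_{i+1}=B_i\times S$ by (A3).
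\end{proof}

Let $J$ be a solvable instance, let $Z$ be a set of at most two variables, and put $k=K_0$. Let $\mathcal G$ be the list of the instances $J[V=w]$ for solutions $w$, together with the instances $J[Z\cup\{y,y'\}=a]$ for all variables $y,y'$ and all $k$-viable $a$. A \emph{column} at $y$ is an element $\rho$ of the product of the domains of $y$ in the members of $\mathcal G$. Each variable of $Z$ has exactly one column. A term $f$ with arguments indexed by $\mathcal G$ gives a tuple in $D_Z$, and an element $f(\rho)/\theta$ of $S$ for each large $y\notin Z$ and each column $\rho$ at $y$. As $f$ varies, these tuples form an algebra $\Gamma$ with coordinates $Z$ and $(y,\rho)$. We record three properties.

\begin{enumerate}[label=($\Gamma$\arabic*)]
\item Suppose that $\gamma\in\Gamma$ and that, for each large $y\notin Z$, all entries $\gamma_{y,\rho}$ lie in one proper subuniverse $E_y$ of $\mathbf S$. Then $J$ has a solution that extends $\gamma_Z$ and lies, modulo $\theta$, in each $E_y$. This follows from Lemma~\ref{lem:test}~(ii) and the induction hypothesis.
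\item If a coordinate $(y',\rho')$ is a function of a coordinate $(y,\rho)$, or of the coordinate $Z$, then all $k$-viable tuples on $Z\cup\{y,y'\}$ obey this function. To see this, let $f$ be a projection.
\end{enumerate}
Join $y$ to $y'$ by an \emph{edge} with label $\alpha\in\operatorname{Aut}\mathbf S$ if some coordinate $(y,\rho)$ takes all values in $S$ and some coordinate $(y',\rho')$ is its image under $\alpha$. Reversed edges carry inverse labels.
\begin{enumerate}[label=($\Gamma$\arabic*),resume]
\item If $a\in\Omega_{k+2}(J,Z)$, then there are classes $s_y\in S$ that respect all edge labels, such that each $s_y$ contains a $k$-viable value of $y$ in $J[Z=a]$. At one variable $y_0$, we may prescribe the class of any $(k+1)$-viable value $c$ of $J[Z=a]$.
\end{enumerate}
For ($\Gamma$3), apply (P) to $J[Z=a][y_0=c]$ along walks from $y_0$. By ($\Gamma$2) the classes of the values follow the labels, and a closed walk returns to $c$. This defines $s$ on the component of $y_0$. The other components are treated in the same way.

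Write $T_y$ for the set of true values of $y$. A large variable is \emph{covered} if $T_y$ meets every $\theta$-class.

\begin{lem}\label{lem:cover}
Let $J$ be solvable. Suppose that, for each large $y$, the set $T_y$ meets every absorbing subuniverse of every subalgebra of $\M^\circ$ that contains $T_y$. Then every $(K_0+1)$-full large variable $v$ is covered.
\end{lem}

\begin{proof}
Take $Z=\varnothing$. Let $Y$ be the union of the components that contain $v$ or a covered variable. By ($\Gamma$2) and ($\Gamma$3), each $y\in Y$ has $k$-viable values in all classes, so every coordinate $(y,\rho)$ with $y\in Y$ takes all values in $S$. Let $\Gamma_0$ be the projection of $\Gamma$ to the other coordinates. No coordinate belonging to $Y$ is a function of $\Gamma_0$, since Lemma~\ref{lem:rel}~(i) would give an edge leaving $Y$.

Let $B$ be a minimal absorbing subuniverse of $\Gamma_0^\circ$. We claim that some $b\in B$ has $b_{y,\rho}\in T_y/\theta$ for all $(y,\rho)$. Impose these conditions one at a time. The subalgebra $C\leq\Gamma_0$ defined by the conditions so far contains the tuples coming from solutions. Hence its projection to the next coordinate $(y,\rho)$ contains $T_y/\theta$. The projection of $B\cap C$ absorbs it, and so meets $T_y/\theta$ by hypothesis. This proves the claim.

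Take $s$ from ($\Gamma$3) with $s_v$ arbitrary. By Lemma~\ref{lem:rel}~(ii), $\Gamma$ contains the tuple that extends $b$ and equals $s_y$ at all $(y,\rho)$ with $y\in Y$. For $y\notin Y$ the subuniverse $T_y/\theta$ is proper. So ($\Gamma$1) gives a solution with the value of $v$ in $s_v$.
\end{proof}

\begin{lem}\label{lem:mergefree}
Let $J$ be solvable with all large variables covered. If $x_0,x_1$ are large and all pairs in $\Delta$ are $(K_0+2)$-viable on $(x_0,x_1)$, then some solution has $x_0=x_1$.
\end{lem}

\begin{proof}
Take $Z=\{x_0,x_1\}$. The projection $\Gamma_0$ of $\Gamma$ to $Z$ contains $\Delta$. A minimal absorbing subuniverse of $\Gamma_0^\circ$ is subdirect in $M^2$, since $\M^\circ$ is absorption-free. By Lemma~\ref{lem:loop} it contains a pair $b\in\Delta$. Take $s$ from ($\Gamma$3) for this pair. By ($\Gamma$2) and Lemma~\ref{lem:rel}~(ii), the tuple given by $b$ and $s$ lies in $\Gamma$. Apply ($\Gamma$1).
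\end{proof}

\section{Instances with unique true values}\label{sec:unique}

\noindent A \emph{marked instance} is a solvable instance in which each large variable $y$ has only one true value $0_y$, together with an idempotent binary polymorphism $\vee$. We allow $\vee$ to be a projection. The \emph{sort} of a large variable $y$ is the pair $(0_y,\vee_y)$; there are finitely many sorts. A sort is \emph{polar} if $\vee_y$ has an absorbing element $\infty_y\neq0_y$.

A set $\Theta$ of sorts is \emph{good} if, for some $k$, all marked instances with sorts in $\Theta$ are $k$-exact. Otherwise it is \emph{bad}. The empty set is good. We will show that every set is good, starting with the set of polar sorts.

\subsection{Minimal bad sets}

\begin{lem}\label{lem:bad}
Let $\Theta$ be a minimal bad set. For every $k$, some marked instance with sorts in $\Theta$ has a $k$-full variable of each sort in $\Theta$. Moreover, one of the following holds.
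\begin{enumerate}[label=(\alph*)]
\item There is a term $t$ in the operations of $\V$ and $\vee$ such that, on each sort in $\Theta$, the operation $x\wedge y=t(x,y,0)$ is idempotent and has $0$ as an absorbing element.
\item No sort in $\Theta$ is polar, and $\M^\circ$ is absorption-free. For each sort in $\Theta$, the element $0$ lies in every absorbing subuniverse of every subalgebra of $\M^\circ$ containing $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k_0$ witness that all proper subsets of $\Theta$ are good. Take a marked instance $I$ with sorts in $\Theta$ that is not $(k+r+k_0)$-exact. Then $I^{(k)}$ is not $k_0$-exact, so it has large variables of all sorts in $\Theta$. This is the first claim.

In this proof, \emph{polynomials} are terms in the operations of $\V$, the operation $\vee$ and the constant $0$, acting on all sorts in $\Theta$ at once. By substituting a solution for $0$, a polynomial gives a polymorphism of the instance $I$ above, for which we take $k=k_0$. Suppose that a unary polynomial $\pi$ is not bijective on some sort. Then the retract $\pi^\omega(I)$, marked by $\pi^\omega\circ\vee$, omits this sort and is $k_0$-exact. Its $k_0$-viable values include the images of all values of the $k_0$-full variables of $I$. So $\pi^\omega$ is the constant $0$ on every sort.

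Let $\mathbf E$ be the algebra of unary polynomials, with pointwise operations, and let $N$ be the set of those that are not permutations. We have shown that the members of $N$ are nilpotent. As $N$ is a finite semigroup, all sufficiently long products in $N$ are $0$. The \emph{axis maps} of a polynomial $f$ are the maps $f(0,\dots,x,\dots,0)$, and its \emph{diagonal} is $f(x,\dots,x)$. Call $f$ \emph{thin} if all its axis maps are in $N$.

\medskip
\noindent\textbf{Case 1.} \emph{Some thin binary polynomial $g$ has a bijective diagonal.}

Composing with a permutation, we may assume that $g(x,x)=x$. Put $a(x)=g(x,0)$ and $b(y)=g(0,y)$. If $g(b(y),y)\in N$, replace $g$ by $g(g(x,y),y)$. Otherwise replace it by $g(b(x),y)$. The new polynomial is thin, has a bijective diagonal, and has first axis map $a\circ a$ or $a\circ b$. Repeating this, we reach a thin idempotent $g$ with $g(x,0)=0$. Now put $h_1=g$ and $h_{j+1}(x,y)=g(x,h_j(x,y))$. Then $h_j(x,0)=0$ and $h_j(0,y)=b^j(y)$, so $h_{|M|}$ gives (a).

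\medskip
\noindent\textbf{Case 2.} \emph{There is no such polynomial.}

By induction on the arity, every thin polynomial has its diagonal in $N$. We claim that for binary $h$,
\begin{equation}\label{eq:star}
\text{if $h(0,x)\in N$, then}\quad h(x,x)\in N\iff h(x,0)\in N .
\end{equation}
One implication has just been noted. If the other fails, we may assume that $h(x,0)=x$ and $\nu(x)=h(x,x)\in N$. Take the largest $j\geq0$ with $h(x,\nu^j(x))\in N$. Then $h(x,\nu^j(h(x,y)))$ is thin, and its diagonal $h(x,\nu^{j+1}(x))$ is bijective. This is a contradiction.

Put $\pi\equiv\pi'$ if, for all binary $h$, we have $h(\pi(x),x)\in N\iff h(\pi'(x),x)\in N$. This is a congruence of $\mathbf E$, and by \eqref{eq:star} the class of $0$ is $N$. We show that the quotient $\overline{\mathbf E}$ is abelian.

For a term $f$ of $\V$, define a Boolean function $f^*$ on sets $Q$ of argument positions: $f^*(Q)=1$ if substituting $x$ on $Q$ and $0$ elsewhere gives a permutation. The map $f\mapsto f^*$ preserves height one identities. Since $\Sigma$ is not satisfiable by conjunctions, nor dually by disjunctions, some $f^*$ is not a disjunction. If $f^*(\{i\})=0$ for all $i\in Q$, then $f^*(Q)=0$. Hence there are $i\in Q$ with $f^*(\{i\})=1$ and $f^*(Q)=0$. This yields a polynomial $\ominus$ with $x\ominus0=x$ and $x\ominus x=0$ in $\overline{\mathbf E}$. By \eqref{eq:star}, $0\ominus x$ is a permutation.

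Let $f,f'$ be polynomials whose axis maps agree on $\overline{\mathbf E}$. For $\pi_i\in E$ and binary $h$, the polynomial
\[
h(f(\pi_1(x_1),\dots,\pi_m(x_m)),z)\ \ominus\ h(f'(\pi_1(x_1),\dots,\pi_m(x_m)),z)
\]
is thin, so its diagonal is in $N$. Hence the diagonal of one operand is in $N$ exactly when that of the other is. This says that $f(\pi_1,\dots,\pi_m)\equiv f'(\pi_1,\dots,\pi_m)$. Thus polynomials on $\overline{\mathbf E}$ are determined by their axis maps. Let $\sigma$ be the inverse of $0\ominus x$ and put $x+y=x\ominus\sigma(y)$. Then $0$ is neutral and $x+(0\ominus x)=0$. Comparing axis maps shows that $+$ is commutative and associative, that unary polynomials are additive, and that each polynomial is the sum of its axis maps. So $\overline{\mathbf E}$ is abelian.

Fix a sort and let $B$ absorb a subalgebra of $\M^\circ$ containing $0$. Let $\mathbf E_1$ be generated by the identity and $0$ under the terms of the reduct. The members of $E_1$ that preserve $B$ form an absorbing subuniverse of $\mathbf E_1$. By (A4), its image modulo $\equiv$ contains $0$. So a nilpotent map preserves $B$, and $0\in B$. If $B$ were a proper absorbing subuniverse of $\M^\circ$ itself, the absorbing term would now be thin, although its diagonal is the identity. Finally, if $\vee$ has an absorbing element $\infty$, then the polynomials fixing $\infty$ absorb $\mathbf E$ by $\vee$, and the same argument gives $\infty=0$. This proves (b).
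\end{proof}

\subsection{Shortening chains of deductions}
Once some variables are known to take the value $0$, the test may force others to take it, and so on for unboundedly many rounds. With $\wedge$ available, the outcome is reached at constant depth. The reason is that deductions at full variables follow paths, while the remaining deductions form a small instance.

\begin{lem}\label{lem:zero}
For every $k$ there is $k'$ with the following property. Let $I$ have a solution $w$ and a binary polymorphism $\wedge$ which, at each large variable $y$, is idempotent with absorbing element $w_y$. Then there is a set $Z$ of large variables such that
\begin{enumerate}[label=(\roman*)]
\item $\Omega_{k'}(I,y)=\{w_y\}$ for all $y\in Z$;
\item every large variable of $I[Z=w]$ has at least two $k$-viable values in that instance.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be the set of large variables that are not $k$-full. We generate \emph{facts} $(x,N)$, with $x$ large and $w_x\in N\subseteq M$. For large $y$, let $N_y$ be the intersection of $\Omega_k(I,y)$ and the sets $\Omega_k(I[x\in N],y)$ over all facts $(x,N)$ obtained so far. Start with no facts, and apply the following rules until nothing changes.
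\begin{enumerate}[label=(\arabic*)]
\item If $y\in F$ and $N_y=\{w_y\}$, add $(y,\{w_y\})$.
\item If $(x,N)$ is a fact and $y\notin F$ is large, add $(y,\Omega_k(I[x\in N],y))$.
\end{enumerate}
At the end put $Z=\{y\mid N_y=\{w_y\}\}$. For $y\in Z$, the sets in the facts at $y$ intersect in $\{w_y\}$.

Every fact $(y,N)$ satisfies $N\wedge M\subseteq N$ and $M\wedge N\subseteq N$. For rule (2) this follows from Lemma~\ref{lem:test}~(ii), because $y$ is $k$-full. Let $y\notin Z$ be large and take $c\in N_y\setminus\{w_y\}$. The instance $I[y=c]$ and all the instances $I[x\in N][y=c]$, for facts $(x,N)$, are $k$-viable. An iterate of $\wedge$ maps their product into $I[Z=w][y=c]$. This proves (ii).

Consider a set $N'=\Omega_k(I[x'\in N],y)$, where $(x',N)$ is a fact. It is the last member of a chain that starts with a fact $(x,\{w_x\})$ from rule (1) and continues by steps $N_{i+1}=\Omega_k(I[x_i\in N_i],x_{i+1})$. If $x\neq y$, then
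\begin{equation}\label{eq:chain}
(w_x,a)\in\Omega_{k+1}(I,\{x,y\})\quad\text{implies}\quad a\in N' .
\end{equation}
Indeed, apply (P) to $I[x=w_x][y=a]$ along the variables of the chain. By induction the $i$th value lies in $N_i$.

Let $I_F$ consist of the variables in $F$, with their domains in $I^{(k+1)}$ and the binary constraints $\Omega_{k+1}(I,\{x,y\})$ between them. By \eqref{eq:chain} and induction on the order in which facts are added, every solution of $I_F$ equals $w$ on $Z\cap F$. Since $I_F$ is small, we get $\Omega_{k_1}(I,x)=\{w_x\}$ for $x\in Z\cap F$, where $k_1=k+1+r+K_0$. Finally, let $y\in Z\setminus F$ and let $a$ be $(k_1+1)$-viable at $y$. For each $x\in Z\cap F$, the value $a$ extends to a $k_1$-viable pair on $\{x,y\}$, which must be $(w_x,a)$. By \eqref{eq:chain}, $a\in N_y$. So (i) holds with $k'=k_1+1$.
\end{proof}

\subsection{Absorbing elements}

\begin{lem}\label{lem:gap}
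Let $I$ be $(k+2r+K_0)$-viable, with an idempotent binary polymorphism $\vee$ that has an absorbing element $\infty_y$ at each large variable $y$. Let $X$ be the set of large $y$ at which $\infty_y$ is $(k+r)$-viable. Then there is a marked instance $J$, with only polar sorts, such that
\begin{enumerate}[label=(\roman*)]
\item each large variable of $J$ is large in $I$ and has only one $(k+2r+K_0)$-viable value in $I$;
\item if $J$ is $k$-exact, then $I$ has a solution equal to $\infty$ on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I^-$ be the projection of $I$ to $V\setminus X$, and let $W$ be its set of solutions. The same projection of $I^{(k+r)}$ is small. So $W\neq\varnothing$, and each $(k+2r+K_0)$-viable value of $I$ outside $X$ is true in $I^-$.

For each constraint $c$ of $I$, let $B_c$ be the set of tuples in its projection that satisfy $c$ when extended by $\infty$ on $X$. An iterate of $\vee$ shows that $I[X=\infty]$ is $(k+r)$-viable. So $B_c$ contains a tuple $b_c$ that is $k$-viable in $I^-$. Also, $B_c$ absorbs the projected relation by $\vee$.

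Regard $W$ as an algebra with the operations of $\V$ and $\vee$. Let $W_0$ be minimal among the subuniverses absorbing it by $\vee$, and let $u\in W_0$. Apply Lemma~\ref{lem:collapse} to the unary polymorphisms of $I^-$ that preserve $W_0$ and all $B_c$. We get one, say $\pi$, that is constant on $W_0$. Put $e=(x\mapsto\pi(x\vee u))^\omega$. Then $e$ preserves all $B_c$ and maps $W$ to a single solution $w$. Let $J=e(I^-)$, marked by $e\circ\vee$. Its only solution is $w$.

If $y$ is large in $J$, then $e_y$ is the identity. So $w_y$ is the only true value of $y$ in $I^-$, which gives (i). Also $x\mapsto x\vee u_y$ is injective, so $w_y=u_y\neq\infty_y$, and the sort is polar. If $J$ is $k$-exact, then each $e(b_c)$ is a restriction of $w$. As $e(b_c)\in B_c$, the extension of $w$ by $\infty$ solves $I$.
\end{proof}

\begin{lem}\label{lem:polar}
The set of polar sorts is good.
\end{lem}

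\begin{proof}
Otherwise it contains a minimal bad set $\Theta$, which must satisfy Lemma~\ref{lem:bad}~(a). Let $k'$ be given by Lemma~\ref{lem:zero} for $k=2K_0+2r$. Take a marked instance $I$ with sorts in $\Theta$ and a $(k'+2r+K_0)$-full large variable $y$. Let $w$ be a solution, and let $Z$ be given by Lemma~\ref{lem:zero} for the polymorphism $t(\cdot,\cdot,w)$.

Then $y\notin Z$. Since the pruning $I^{(k')}$ fixes $Z$ to $w$, the value $\infty_y$ is $(K_0+r)$-viable in $I[Z=w]$. Apply Lemma~\ref{lem:gap}, with $K_0$ in the role of $k$, to this solvable instance. By Lemma~\ref{lem:zero}~(ii) and Lemma~\ref{lem:gap}~(i), the instance $J$ is small and hence $K_0$-exact. So $\infty_y$ is true in $I$, contradicting $\infty_y\neq0_y$.
\end{proof}

For a binary polymorphism $\vee$, let $\delta(x)=x\vee x$, write $\delta^\omega=\delta^m$, and put $x\vee'y=\delta^{2m-1}(x\vee y)$. We call $\vee'$ the \emph{normalization} of $\vee$. It keeps the absorbing elements of $\vee$, and it restricts to an idempotent polymorphism of the retract by $\delta^\omega$.

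\begin{prop}\label{prop:elem}
There is $K_1$ such that every $K_1$-viable instance is solvable, provided that it has a binary polymorphism with an absorbing element at each large variable.
\end{prop}

\begin{proof}
Normalize and pass to the retract. Then apply Lemma~\ref{lem:gap}, with $k$ from Lemma~\ref{lem:polar}.
\end{proof}

\begin{prop}\label{prop:unique}
There is $K_2$ such that every solvable instance in which each large variable has only one true value is $K_2$-exact.
\end{prop}

\begin{proof}
Otherwise there is a minimal bad set $\Theta$. Take a marked instance $I$ with sorts in $\Theta$, a solution $w$, and a large variable $y$ that is both $K_1$-full and $(K_0+1)$-full. Suppose that Lemma~\ref{lem:bad}~(a) holds. For any $a\neq0_y$, the instance $I[y=a]$ has the polymorphism $t(\cdot,\cdot,w)$, so it is solvable by Proposition~\ref{prop:elem}. If Lemma~\ref{lem:bad}~(b) holds, then $y$ is covered, by Lemma~\ref{lem:cover}. In both cases $y$ has a second true value, a contradiction.
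\end{proof}

\section{Completing the induction}\label{sec:end}

\noindent We first show that, in a solvable instance, an absorbing subuniverse containing a sufficiently viable tuple contains a true one.

\begin{prop}\label{prop:abs}
There is $K_3$ with the following property. Let $I$ be solvable and let $Z$ be a set of variables. Let $C\leq\mathbf D_Z^\circ$ contain all true tuples on $Z$, and let $B$ absorb $C$. If $B$ contains a $K_3$-viable tuple, then it contains a true tuple.
\end{prop}

\begin{proof}
Put $K_3=K_2+r+K_1$. Let $B$ absorb $C$ by an $m$-ary term $f$ of the reduct, and let $c_0$ be a cyclic term of the reduct of odd arity $2h+1>m$. With indices taken cyclically, the term
\[
c(x_1,\dots,x_{2h+1})=c_0\bigl(f(x_1,\dots,x_m),f(x_2,\dots,x_{m+1}),\dots\bigr)
\]
is cyclic and witnesses the same absorption.

Let $\mathbf W$ be the algebra of solutions and let $W'$ be a minimal absorbing subuniverse of $\mathbf W^\circ$. Apply Lemma~\ref{lem:collapse} to the absorption-free algebra on $W'$, the term $c$, and the unary polymorphisms that preserve $B$ and $W'$. Taking a power, we get a retraction $e$ that preserves $B$ and maps $W'$ to one element $w\in W'$. Put $I_1=e(I)$ and $I_2=I_1^{(K_2)}$. The operation
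\[
g(x,x')=e\bigl(c(\underbrace{x,\dots,x}_h,\underbrace{x',\dots,x'}_h,w)\bigr)
\]
is a polymorphism of $I_1$ that preserves $B$ and $w$.

Let $y$ be large in $I_1$, with set of true values $T_y$. Since $e_y$ is the identity, $W'$ projects to $\{w_y\}$, and so $\{w_y\}$ absorbs $\mathbf T_y^\circ$. Let $a\in T_y$. The tuple with $h$ entries $a$ followed by $h+1$ entries $w_y$ has a cyclic shift in which the entries $a$ occupy disjoint positions. By (A5), $c$ takes the value $w_y$ on one of these two tuples, and hence on all their cyclic shifts. Thus
\begin{equation}\label{eq:g}
g(a,w_y)=g(w_y,a)=w_y\qquad\text{for all }a\in T_y .
\end{equation}

Let $\pi$ be any unary polymorphism of $I_1$ that sends $T_y$ to $w_y$ for every large $y$ of $I_1$. By Proposition~\ref{prop:unique}, $\pi^\omega(I_1)$ is $K_2$-exact. If $y$ is large in $I_2$, then all values in $\pi^\omega(M)$ are $K_2$-viable at $y$ in this retract. So they are true, and they equal $w_y$. Hence $\pi^N$ is constant at $y$, where $N=|M|$.

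Define $g_1=g$ and $g_{j+1}(x,x')=g(g_j(x,x'),x')$. Then define $h_1=g_N$ and $h_{j+1}(x,x')=g_N(x,h_j(x,x'))$. By \eqref{eq:g}, the preceding paragraph applies to $\pi(x)=g(x,w)$ and to $\pi(x)=g_N(w,x)$. At the large variables of $I_2$ we therefore have $g_N(x,w)=w$, and then $h_N(x,w)=h_N(w,x)=w$.

So $h_N$ is a polymorphism of $I_2$ that preserves $B$ and has absorbing elements at the large variables. The set $B$ contains a $K_1$-viable tuple of $I_2$. Applying $(x\mapsto h_N(x,x))^\omega$ to it, we get a $K_1$-viable $b\in B$ that is fixed by the normalization of $h_N$. By Proposition~\ref{prop:elem}, $I_2[Z=b]$ is solvable.
\end{proof}

\begin{prop}\label{prop:merge}
There is $K_4$ with the following property. Let $J$ be solvable and let $x_0,x_1$ be large. If all pairs in $\Delta$ are $K_4$-viable on $(x_0,x_1)$, then some solution has $x_0=x_1$.
\end{prop}

\begin{proof}
Put $K_4=K_3+2r+2K_0+3$. Suppose first that $\M^\circ$ is absorption-free. By Proposition~\ref{prop:abs}, $J^{(K_3)}$ satisfies the hypothesis of Lemma~\ref{lem:cover}. After a second pruning at depth $K_0+1$, all large variables are covered, and Lemma~\ref{lem:mergefree} applies.

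Now let $S_0\neq M$ be a minimal absorbing subuniverse of $\M^\circ$. By Proposition~\ref{prop:abs}, some solution has $(x_0,x_1)\in S_0^2$, and every $K_3$-full large variable has a true value in $S_0$. Replace $J$ by $J^{(K_3)}$, so that the latter holds for all large variables. The relation $\Omega=\Omega_{K_0}(J,\{x_0,x_1\})$ contains $\Delta$.

Let $\mathbf W$ be the algebra of solutions. The solutions with $(x_0,x_1)\in S_0^2$ absorb $\mathbf W^\circ$, so they include a minimal absorbing subuniverse $W'$. Let $Q$ be the projection of $W'$ to $(x_0,x_1)$. Let $g$ witness both that $W'$ absorbs $\mathbf W^\circ$ and that $S_0$ absorbs $\M^\circ$. A \emph{translation} is a unary polymorphism obtained by substituting elements of $W'$ for all arguments of $g$ but one.

No translation is bijective at a large variable $y$. Indeed, it maps $T_y$ into the projection of $W'$ to $y$, so we are done unless this projection is $T_y$. In that case $\{u\in W'\mid u_y\in S_0\}$ is nonempty and absorbs $W'$, so it equals $W'$. The translation then maps $M$ into $S_0$.

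It follows that, if a nonempty product $e$ of translations satisfies $e^2=e$, then $e(J)$ is small and $e$ maps $\Omega$ to true pairs. In a finite semigroup, every sufficiently long product has such a factor $e$. Translations preserve $\Omega$ and map true pairs into $Q$. So all sufficiently long products of translations map $\Omega$ into $Q$. In other words, $Q$ absorbs $\Omega$ by the term obtained by composing $g$ with itself along a sufficiently deep complete tree. Both projections of $Q$ therefore absorb $\M^\circ$. They lie in $S_0$, so they equal $S_0$. By Lemma~\ref{lem:loop}, $Q$ meets $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
By Proposition~\ref{prop:aff}, it remains to finish the induction step when $\M$ has no nontrivial abelian quotient. Let $I$ be $(K_4+r+K_0)$-viable and let $X$ be its set of $K_4$-full large variables. The projection of $I^{(K_4)}$ to $V\setminus X$ is small and $K_0$-viable, so it is solvable. Hence $I$ becomes solvable if each variable in $X$ is split into one copy for each constraint.

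Merge the copies again, two at a time. By Lemma~\ref{lem:test}~(iii), in every intermediate instance all pairs in $\Delta$ are $K_4$-viable on any two copies of the same variable. By Proposition~\ref{prop:merge}, each merge preserves solvability. So $I$ is solvable.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection*{Which degrees occur?}
Given finitely many templates, form a structure on the product of their domains, with each relation acting on its own factor. Its CSP is equivalent to the family of the given CSPs. Thus every family consisting of $\CSP(\mathbb E)$ and finitely many of the problems $\CSP(\mathbb O)$ and $\CSP(\mathbb L_p)$ is equivalent to a finite template CSP. By~\cite{BDJN}, the template can be taken to be a digraph. Theorem~\ref{thm:main} therefore lists exactly the degrees of finite template CSPs, and of digraph homomorphism problems. We do not claim that the listed degrees are distinct. That is a question about the classes L, NL, $\ModL$, P and NP alone.

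\subsection*{Many-one reductions}
Our algorithm nests oracle calls of different kinds. When the profile contains two primes, or a prime and $\CSP(\mathbb O)$, we do not know how to flatten this nesting. \emph{What are the many-one degrees of these problems, and can the necessary depth of nesting be read off from the polymorphisms?}

\subsection*{The depth of the test}
The induction passes through all small algebras of $\V$ and gives a very large value of $k$. \emph{Does a depth polynomial in the size of the domain and the arity suffice?}

\subsection*{Finding a solution}
The proof shows that a solution exists, but merges variables one pair at a time. \emph{Can a solution always be constructed by circuits of constant depth with oracle gates for the profile?}

\begin{thebibliography}{99}

\bibitem{Aic} E.~Aichinger. Bounding the free spectrum of nilpotent algebras of prime power order. \emph{Israel J. Math.} 230, 2019.

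\bibitem{ABISV} E.~Allender, M.~Bauland, N.~Immerman, H.~Schnoor and H.~Vollmer. The complexity of satisfiability problems: refining Schaefer's theorem. \emph{J. Comput. System Sci.} 75, 2009.

\bibitem{BBBKZ} L.~Barto, Z.~Brady, A.~Bulatov, M.~Kozik and D.~Zhuk. Unifying the three algebraic approaches to the CSP via minimal Taylor algebras. \emph{TheoretiCS} 3, article 14, 2024.

\bibitem{BK} L.~Barto and M.~Kozik. Absorbing subalgebras, cyclic terms, and the constraint satisfaction problem. \emph{Log. Methods Comput. Sci.} 8(1), 2012.

\bibitem{BKN} L.~Barto, M.~Kozik and T.~Niven. The CSP dichotomy holds for digraphs with no sources and no sinks. \emph{SIAM J. Comput.} 38, 2009.

\bibitem{BKW} L.~Barto, M.~Kozik and R.~Willard. Near unanimity constraints have bounded pathwidth duality. \emph{LICS}, 2012.

\bibitem{BOP} L.~Barto, J.~Opr\v{s}al and M.~Pinsker. The wonderland of reflections. \emph{Israel J. Math.} 223, 2018.

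\bibitem{BB} J.~Berman and W.~Blok. Free spectra of nilpotent varieties. \emph{Algebra Universalis} 24, 1987.

\bibitem{Bod} M.~Bodirsky. Graph homomorphisms and universal algebra. arXiv:2602.14243, 2026.

\bibitem{Bul} A.~Bulatov. A dichotomy theorem for nonuniform CSPs. \emph{FOCS}, 2017.

\bibitem{BJK} A.~Bulatov, P.~Jeavons and A.~Krokhin. Classifying the complexity of constraints using finite algebras. \emph{SIAM J. Comput.} 34, 2005.

\bibitem{BDJN} J.~Bul\'in, D.~Deli\'c, M.~Jackson and T.~Niven. A finer reduction of constraint problems to digraphs. \emph{Log. Methods Comput. Sci.} 11(4:18), 2015.

\bibitem{BDHM} G.~Buntrock, C.~Damm, U.~Hertrampf and C.~Meinel. Structure and importance of logspace-MOD classes. \emph{Math. Systems Theory} 25, 1992.

\bibitem{DK} V.~Dalmau and A.~Krokhin. Majority constraints have bounded pathwidth duality. \emph{European J. Combin.} 29, 2008.

\bibitem{DL} V.~Dalmau and B.~Larose. Maltsev + Datalog $\Rightarrow$ symmetric Datalog. \emph{LICS}, 2008.

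\bibitem{DS} D.~Deli\'c and A.~Syed. Maltsev constraint satisfaction problems and deterministic logspace with counting. arXiv:2609.30757, 2026.

\bibitem{ELT} L.~Egri, B.~Larose and P.~Tesson. Symmetric Datalog and constraint satisfaction problems in logspace. \emph{LICS}, 2007.

\bibitem{FV} T.~Feder and M.~Vardi. The computational structure of monotone monadic SNP and constraint satisfaction. \emph{SIAM J. Comput.} 28, 1998.

\bibitem{FM} R.~Freese and R.~McKenzie. \emph{Commutator Theory for Congruence Modular Varieties}. Cambridge University Press, 1987.

\bibitem{HRV} U.~Hertrampf, S.~Reith and H.~Vollmer. A note on closure properties of logspace MOD classes. \emph{Inform. Process. Lett.} 75, 2000.

\bibitem{HM} D.~Hobby and R.~McKenzie. \emph{The Structure of Finite Algebras}. Contemporary Mathematics 76, AMS, 1988.

\bibitem{Kaz} A.~Kazda. $n$-permutability and linear Datalog implies symmetric Datalog. \emph{Log. Methods Comput. Sci.} 14(2:3), 2018.

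\bibitem{Koz} M.~Kozik. Weak consistency notions for all the CSPs of bounded width. \emph{LICS}, 2016.

\bibitem{LT} B.~Larose and P.~Tesson. Universal algebra and hardness results for constraint satisfaction problems. \emph{Theoret. Comput. Sci.} 410, 2009.

\bibitem{Mar} M.~Mar\'oti. Tree on top of Maltsev. Manuscript.

\bibitem{OC} A.~\'O~Conghaile. Cohomology in constraint satisfaction and structure isomorphism. \emph{MFCS}, 2022.

\bibitem{Rei} O.~Reingold. Undirected connectivity in log-space. \emph{J. ACM} 55, 2008.

\bibitem{Sch} T.~Schaefer. The complexity of satisfiability problems. \emph{STOC}, 1978.

\bibitem{Zhu} D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM} 67, 2020.

\bibitem{Zhu26} D.~Zhuk. Universal algorithms for the constraint satisfaction problem. arXiv:2612.39321, 2026.

\end{thebibliography}

\end{document}
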